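# The one-dimensional area law is tight up to logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of a nearest-neighbour chain with spectral gap $\Delta$ has entanglement entropy $\tilde O(1/\Delta)$. The best known examples reach $\Delta^{-1/2}$. We close this gap up to logarithms. We construct chains of $d$ sites, with fixed local dimension and bounded interactions, whose gap is $\Omega(1/(d\log^{14}d))$ and whose unique ground state has entropy $\Omega(d)$. Approximating these states requires tensor-train rank $\exp\tilde\Omega(1/\Delta)$. We also show that the recent rank bound of Gelß, Matera, Schneider and Uschmajew for nearest-neighbour linear systems is essentially sharp at high accuracy.

## 1. Introduction

A *chain* is a Hermitian operator $H=\sum_{i=1}^{d-1}H_{i,i+1}$ on $(\mathbb C^q)^{\otimes d}$, where $H_{i,i+1}$ acts on sites $i,i+1$ and $\|H_{i,i+1}\|\le1$. Its gap $\Delta$ is the difference between its two lowest eigenvalues.

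A cut of the line reshapes a unit vector into a matrix. The singular values $\sigma_k$ of this matrix are the *Schmidt coefficients*, and $S=-\sum\sigma_k^2\log\sigma_k^2$ is the *entanglement entropy*. The largest matrix rank over all cuts is the *tensor-train (TT) rank*. The symbols $\tilde O,\tilde\Omega$ hide polylogarithmic factors.

### Previous results

Gottesman and Hastings [6] asked how entangled a ground state can be for a given gap and fixed $q$.

**Upper bounds.** Hastings [7] proved $S\le e^{O(1/\Delta)}$. Arad, Kitaev, Landau and Vazirani [4], with a step completed by Huang [9], proved $S\le\tilde O(1/\Delta)$. They also showed that Schmidt rank $\exp\tilde O(1/\Delta)$ suffices for constant accuracy across any cut. Both papers suggest that the entropy bound may be tight up to logarithms.

**Lower bounds.** Irani [11] obtained $S=\Omega(\Delta^{-1/12})$, and Gottesman and Hastings obtained $\tilde\Omega(\Delta^{-1/4})$. The record is $\Omega(\Delta^{-1/2})$, due to Anshu, Balasubramanian, Haferkamp, Harrow and Tan [3] in September 2026. They state as an open conjecture that entropy $\Theta(d)$ is compatible with gap $\Theta(1/d)$.

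**Linear systems.** Gelß, Matera, Schneider and Uschmajew [5] carried the method of [4] over to linear equations and ODEs. Suppose $A$ is a positive definite nearest-neighbour operator with condition number $\kappa$, and $b$ has rank one. Their Theorem 3.1 approximates $A^{-1}b$ to relative error $\epsilon$ with TT rank $\exp O(\sqrt\ell\log\ell)$, where $\ell=O(\sqrt\kappa\log(\kappa/\epsilon))$. They give no lower bounds. They set eigenproblems aside because it is unclear how much overlap a low-rank starting vector can have with the eigenvector.

### New results

**Theorem 1.** There are absolute constants $q$ and $c>0$ such that, for every sufficiently large $d$, some real chain on $(\mathbb C^q)^{\otimes d}$ has a unique ground state and gap
$$\Delta\ \ge\ \frac{c}{d\,\log^{14}d},$$
and across some cut every Schmidt coefficient of the ground state is at most $e^{-cd}$.

**Corollary 2.** Fix this $q$.

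1. As $\Delta\to0$, the largest ground-state entropy among chains with gap at least $\Delta$ lies between $c/(\Delta\log^{14}(1/\Delta))$ and $\tilde O(1/\Delta)$.
2. For some chains with gap at least $\Delta$, every unit vector of TT rank $r$ has overlap at most $\sqrt r\,e^{-\tilde\Omega(1/\Delta)}$ with the ground state.
3. For arbitrarily large $\beta$, some chain has a Gibbs state at inverse temperature $\beta$ with mutual information $\tilde\Omega(\beta^{1/2})$ across a cut.

So the exponent in the Gottesman–Hastings problem is exactly $1$, and the conjecture of [3] holds up to a polylogarithmic factor in the gap. We do not know whether this factor can be removed, and we have not optimized the power $14$.

For item 3, Kuwahara, Alhambra and Anshu [12] proved that the optimal exponent lies in $[1/5,2/3]$. The chains of [3] would give the lower bound $1/3$.

**Theorem 3.** There is an absolute constant $C$ with the following property. For all $\kappa\ge2$ and $r\ge2$ there are a positive definite nearest-neighbour operator $A$, with local dimension $100$ and condition number at most $\kappa$, and a rank-one tensor $b$, such that every $u$ of TT rank at most $r$ satisfies
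$$\frac{\|u-A^{-1}b\|}{\|A^{-1}b\|}\ \ge\ \exp\Big(-C\log r-C\frac{\log^2r}{\sqrt\kappa}\Big).$$

Put $\Lambda=\kappa^{1/4}\sqrt{\log(1/\epsilon)}$. For small $\epsilon\le e^{-\sqrt\kappa}$, Theorem 3 and [5] together place the logarithm of the worst-case rank between $c\Lambda$ and $C\Lambda\log\Lambda$.

### The idea

As in [1, 3], we single out a maximally entangled state as the common fixed vector of a few unitaries $U_j$, each a single layer of gates. A Feynman–Kitaev clock applies such a layer with one diffusing particle, which gives gap $d^{-2}$.

A Fermi sea has gap $d^{-1}$. The authors of [3] suggested using one, referring also to the periodic clocks of [10]. They identified two obstacles: synchronizing the particles, and passing from one unitary to several. We overcome these as follows.

- Each $U_j$ gets a half-filled ring of particles, called a *tape*. Every $T$-th particle is a marker, with $T\asymp\log d$. Markers apply gates as they pass.
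- The number of particles in an interval fluctuates by less than $T/2$ with overwhelming probability. The markers are therefore synchronized automatically, and a tape at rest almost never applies a gate.
- A small controller at one end of the line pumps one tape at a time, in the spirit of a Thouless pump [14]. Pumping $2T$ particles applies all of $U_j$.
- The pump has to move gradually to avoid Anderson's orthogonality catastrophe [2]. Logarithmically many steps per particle suffice.

The controller thus performs a walk of polylogarithmic length, at a rate only polylogarithmically below the gap of the tapes.

**Conventions.** The letters $c,C$ denote positive absolute constants that may change from line to line. Logarithms are natural. $\Pi[\cdot]$ is the orthogonal projector onto a vector or subspace. In Sections 2–7, $m$ is a large integer, and $N,T$ are the powers of two with
$$2m+2\le N<4m+4,\qquad n=2N,\qquad 60\log n\le T<120\log n .$$
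In particular $2T\mid N$ and $3\nmid N$.

## 2. The data register

A *cell* consists of two qubits. The data space $\mathcal D$ is a row of $2m$ cells, split into two halves. Let
$$\Phi=2^{-m}\sum_{a\in\mathbb F_2^{2m}}|a\rangle\otimes|a\rangle .$$
A *layer* is a product of gates on disjoint sets of qubits. Each gate acts within one cell or two adjacent cells, and within one half.

Layers with the following property were found in [3]. We give a short independent proof, using the ping-pong argument familiar from proofs of relative property (T), as in [13].

**Lemma 4.** There are real layers $U_1,\dots,U_{10}$ that fix $\Phi$ and satisfy
$$\operatorname{dist}(\phi,\mathbb C\Phi)\le32\max_j\|U_j\phi-\phi\|\qquad(\phi\in\mathcal D).\tag{1}$$

*Proof.* Write a basis string of one half as $(x,y)\in\mathbb F_2^m\times\mathbb F_2^m$, with $(x_i,y_i)$ in cell $i$. Let $(Sx)_{i+1}=x_i$ and $(Sx)_1=0$. Define the involutions
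$$g_1(x,y)=(x,y+Sx),\quad g_2(x,y)=(x+Sy,y),\quad g_3(x,y)=(x,y+x).$$
These maps and their transposes permute the basis, and each is a layer of CNOT gates. Add the Pauli matrices $X,Z$ on each qubit of cell $m$. This gives ten real unitaries $V_j$. Put $U_j=V_j\otimes V_j$, which fixes $\Phi$.

It suffices to treat a unit vector $\phi\perp\Phi$. Let $\theta=\max_j\|U_j\phi-\phi\|\le2$. View $\phi$ as a matrix $2^{-m}\sum_{a,b}f(a,b)X^aZ^b$, on which $U_j$ acts by conjugation with $V_j$. Then $|f|^2$ is a probability distribution, and $f(0,0)=0$. The layer of a linear map $g$ permutes the indices by $(a,b)\mapsto(ga,g^{-\top}b)$.

Let $\mu$ be the marginal law of $a$. Then $|\mu(g_iE)-\mu(E)|\le2\theta$ for every set $E$. Conjugation by $Z$ changes the sign of $f$ wherever the corresponding bit of $a$ is $1$. So $a$ is nonzero in cell $m$ with probability at most $\theta^2/2\le\theta$.

Classify $a\ne0$ by the content $10$, $11$ or $01$ of its last nonzero cell. If that cell is not cell $m$, then $g_1$ maps classes $10,11$ into $01$, and $g_2$ maps classes $01,11$ into $10$. Also $g_3$ maps class $10$ into $11$. Hence
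$$\mu_{10}+\mu_{11}\le\mu_{01}+3\theta,\qquad\mu_{01}+\mu_{11}\le\mu_{10}+3\theta,\qquad\mu_{10}\le\mu_{11}+2\theta .$$
These give $\mu_{11}\le3\theta$, $\mu_{10}\le5\theta$ and $\mu_{01}\le8\theta$. So $\Pr(a\ne0)\le16\theta$.

The transposed maps and the $X$ gates give $\Pr(b\ne0)\le16\theta$ in the same way. Therefore $1\le32\theta$. ∎

## 3. A Fermi sea and a pump

Consider a ring with sites $1,\dots,n$, each empty or occupied. Let $\nu_x$ be the occupation number of site $x$. Let $\tau_x$ move a particle from $x$ to an empty site $x+1$.

We use real symmetric $n\times n$ matrices $h$ whose off-diagonal entries are nonpositive and supported on ring edges. We say that $h$ has *type I* if $h_{n,1}=0$, and *type II* if $h_{1,2}=0$. For such $h$ define
$$\hat h=\sum_xh_{xx}\nu_x+\sum_xh_{x,x+1}(\tau_x+\tau_x^\dagger)-\mathfrak e(h),\tag{2}$$
where $\mathfrak e(h)$ is the sum of the negative eigenvalues of $h$.

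Order the sites as $1,\dots,n$ for type I, and as $2,\dots,n,1$ for type II. In this order particles never pass each other. So $\hat h$ is a free-fermion Hamiltonian with one-particle matrix $h$.

Suppose $h$ is invertible with exactly $N$ negative eigenvalues. Then $\hat h\ge0$ has a one-dimensional kernel and gap $\|h^{-1}\|^{-1}$, counting all particle numbers. The kernel is spanned by the Slater determinant $\Omega_h$ of the negative eigenvectors. By the sign condition we may take $\Omega_h$ to be entrywise nonnegative.

Let $h_0$ be the uniform path: $(h_0)_{x,x+1}=-1$ for $1\le x<n$, with zero diagonal and $(h_0)_{n,1}=0$. Its eigenpairs are
$$-2\cos\frac{p\pi}{n+1},\qquad\varphi_p(x)=\sqrt{\tfrac2{n+1}}\,\sin\frac{p\pi x}{n+1}\qquad(1\le p\le n).$$
Write $\Omega_0=\Omega_{h_0}$ and $N_x=\nu_1+\dots+\nu_x$.

**Lemma 5.** Under the distribution $\Omega_0^2$ the following hold.

(a) Each site is occupied with probability $1/2$.

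(b) With probability at least $1-n^{-20}$, we have $|N_x-x/2|<T/2$ for all $x$.

(c) For each $i\in\mathbb Z_N$, particles $i$ and $i+1$ occupy adjacent ring sites with probability at least $1/5$.

*Proof.* The process is determinantal with kernel $\Gamma_{yz}=\sum_{p\le N}\varphi_p(y)\varphi_p(z)$. Since $\varphi_{n+1-p}(y)^2=\varphi_p(y)^2$, we have $\Gamma_{yy}=1/2$. This is (a).

Write each product of sines as a difference of cosines, and use $|\sum_{p\le N}\cos p\alpha|\le1/|\sin(\alpha/2)|$. This gives $|\Gamma_{yz}|\le2/|y-z|$. Hence
$$\operatorname{Var}N_x=\sum_{y\le x<z}\Gamma_{yz}^2\le4+4\log n .$$
A count in a determinantal process with Hermitian kernel is distributed as a sum of independent Bernoulli variables [8]. Since $e^u\le1+u+u^2$ for $|u|\le1$, we get $\mathbb E\,e^{\pm(N_x-x/2)}\le e^4n^4$. The failure probability in (b) is thus at most $2e^4n^5e^{-T/2}\le n^{-20}$.

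In (c), the probability for $i=N$ is $1/4-\Gamma_{1n}^2\ge1/5$. For $i<N$ we use a discrete Rellich identity.

The formula $\Omega(x)=\det[\varphi_p(x_k)]_{p,k\le N}$ extends $\pm\Omega_0$ from the chamber $\mathcal X=\{0<x_1<\dots<x_N<n+1\}$ to all of $\mathbb Z^N$. The extension is an eigenfunction of the adjacency operator of $\mathbb Z^N$. So is
$$\Theta(x)=\sum_{k\le i}\big(\Omega(x+e_k)-\Omega(x-e_k)\big),$$
with the same eigenvalue. Since $\Omega$ vanishes on the outer boundary of $\mathcal X$, Green's identity gives
$$\sum_{x\in\mathcal X,\ y\notin\mathcal X,\ y\sim x}\Omega(x)\Theta(y)=0 .$$

At each such $y$, exactly one inequality defining $\mathcal X$ has become an equality. The function $\Theta$ is antisymmetric in the first $i$ variables and in the last $N-i$ variables, and it vanishes when $y_N=n+1$. So only two faces contribute.

- On $y_1=0$ we have $\Theta(y)=2\Omega(y+e_1)$. This face contributes $2\Pr(x_1=1)=1$.
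- On $y_i=y_{i+1}$ we have $\Theta(y)=-\Omega(y+e_{i+1})-\Omega(y-e_i)$. This face contributes
$$-\sum_y\big(\Omega(y+e_{i+1})+\Omega(y-e_i)\big)^2\ \ge\ -4\Pr(x_{i+1}=x_i+1).$$

Therefore $\Pr(x_{i+1}=x_i+1)\ge1/4$. ∎

**Lemma 6 (the pump).** There is a cyclic sequence $(h_s)_{s\in\mathbb Z_L}$, starting at $h_0$ and with $L\le CT$, that has the following properties. Each step $s$ is assigned a type, step $0$ has type I, and we write $\Omega_s=\Omega_{h_s}$.

(a) Each $h_s$ has exactly $N$ negative eigenvalues, and $\|h_s^{-1}\|\le Cn$. All ring edges other than $(n,1)$ and $(1,2)$ have entry $-1$.

(b) The overlaps $o_s=\langle\Omega_s,\Omega_{s+1}\rangle$ are at least $1/2$.

(c) The type changes exactly twice, both times between equal matrices. At the change I→II, site $1$ is surely empty in $\Omega_s$. At the change II→I, it is surely occupied.

(d) Each step has one of five *stages* and a *position* $y(s)\in\{0,\dots,T\}$, with $y(0)=0$ and $|y(s+1)-y(s)|\le1$. At most $C$ steps share a position. The stage changes only between two steps of position $0$.

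(e) The difference $h_s-h_0$ is a sum of two matrices of norm at most $C$. The first depends only on the stage and is supported on $\{n,1,2\}$. The second is supported within distance $C$ of the sites $\pm2y(s)$.

Parts (d) and (e) will let us drive the pump with bounded local dimension.

*Proof.* **The loop.** Let $E_x=e_xe_x^\top$ and $h^{\rm I}(v)=h_0+v(E_1-E_n)$. Let $h^{\rm II}(v)$ be the image of $h^{\rm I}(v)$ under the rotation $x\mapsto x+1$. We define a continuous loop with five stages:
$$h^{\rm I}(0)\to h^{\rm I}(1)\Rightarrow h^{\rm II}(-1)\to h^{\rm II}(1)\Rightarrow h^{\rm I}(-1)\to h^{\rm I}(0).$$

Single arrows are *ramps*. Put $F_i=E_{2i+1}-E_{n-2i}$, and extend $F$ to real indices by linear interpolation. The ramp from $h^{\rm I}(v)$ to $h^{\rm I}(v')$ is
$$h(t)=h^{\rm I}(v)+(v'-v)\frac t{2T}\,F_{\min(t,\,2T-t)},\qquad0\le t\le2T.$$
Thus two impurities travel out and back while slowly growing. The position is $\lfloor\min(t,2T-t)\rfloor$. The type II ramp is the rotated copy of this path.

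Double arrows are *transfers*, and they have position $0$. For $\sigma=\pm1$, obtain $g_\sigma$ from $h_0-\sigma(E_2+E_n)$ by setting the first row and column to zero. Consider
$$h=g_\sigma+\sigma zz^\top,\qquad z=e_1-\sigma(be_2+b'e_n).$$
Let $(b,b')$ move at unit speed from $(1,0)$ to $(0,0)$ and then to $(0,1)$. Then $h$ moves from $h^{\rm I}(\sigma)$ to $h^{\rm II}(-\sigma)$.

The first transfer is this path with $\sigma=1$. The second is the reversed path with $\sigma=-1$. At the midpoint, site $1$ is isolated and has energy $\sigma$. It is therefore empty in the first transfer and occupied in the second.

**Invertibility.** Consider a type I ramp matrix $h$, with diagonal $V$. At most six entries of $V$ are nonzero, and they are bounded. They lie on odd sites near the left end and on even sites near the right end. If the left entries sum to $w$, then the right entries sum to $-w$.

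Let $h\varphi=f$, and set $\varphi(0)=\varphi(n+1)=0$. Put $\alpha_i=(-1)^i\varphi(2i+1)$ and $\beta_i=(-1)^i\varphi(2i)$. Then $\beta_0=\alpha_N=0$ and
$$\beta_{i+1}-\beta_i+V_{2i+1}\alpha_i=\pm f(2i+1),\qquad\alpha_{i-1}-\alpha_i+V_{2i}\beta_i=\pm f(2i).$$

Write $\approx$ for equality up to $C\|f\|_1$, and set $\alpha=\alpha_{N/2}$, $\beta=\beta_{N/2}$. The second equation gives $\alpha_i\approx\alpha$ for $i\le N/2$. The first gives $\beta_i\approx\beta$ for $i\ge N/2$.

Summing the first equation over the left half and the second over the right half gives $\beta\approx-w\alpha$ and $\alpha\approx w\beta$. So $(1+w^2)\alpha\approx0$. It follows that all $\alpha_i,\beta_i\approx0$. Thus $\|\varphi\|_\infty\le C\|f\|_1$, and $\|h^{-1}\|\le Cn$.

In a transfer, $h=M^\top(g_\sigma+\sigma E_1)M$, where $M=I+e_1(z-e_1)^\top$ and $\|M^{\pm1}\|\le2$. The bound for $h^{\rm I}(\sigma)$ therefore extends to the whole transfer. By continuity, the number of negative eigenvalues is $N$ along the entire loop.

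**Speed of the ground state.** Let $(\lambda_p,\psi_p)$ be the eigenpairs of $h$, and define the seminorm
$$\|Y\|_h^2=\sum_{\lambda_p<0<\lambda_k}\frac{|\langle\psi_k,Y\psi_p\rangle|^2}{(\lambda_k-\lambda_p)^2}.$$
First-order perturbation theory gives $\|\dot\Omega_h\|=\|\dot h\|_h$. We claim that this is at most $C$.

In the sum we have $|\lambda_p|,|\lambda_k|\le\lambda_k-\lambda_p$. Hence, for real $Y$,
$$\|hY+Y^\top h\|_h\le2\|Y\|_{\rm HS}.\tag{3}$$
In a transfer, $he_1=\sigma z$. So $\dot h=hY+Y^\top h$ with $Y=e_1\dot z^\top$, and (3) proves the claim.

In a ramp, $\dot h$ is a sum of boundedly many terms of two kinds:
$$O(1)\,(E_x-E_{x+2})\ \text{ with }V_{x+1}=0,\qquad\text{and}\qquad O(1/T)\,E_x .$$
For the first kind, $he_{x+1}=-e_x-e_{x+2}$. So (3) applies with $Y=-\frac12e_{x+1}(e_x-e_{x+2})^\top$.

For the second kind it suffices to show $\|E_x\|_h^2\le C\log n$. Let $\psi$ be a unit eigenvector with eigenvalue $|\lambda|\le1$. The quantity
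$$\psi(x)^2+\psi(x+1)^2+\lambda\psi(x)\psi(x+1)$$
is comparable to $\psi(x)^2+\psi(x+1)^2$. It is conserved across sites where $V=0$, and it changes by a bounded factor at each of the at most six other sites. Hence $\psi(x)^2\le C/n$.

By interlacing with $h_0$ and the bound on $\|h^{-1}\|$, the $p$-th eigenvalue on either side of zero has modulus at least $cp/n$. Pairs containing an eigenvalue of modulus above $1$ contribute at most $1$ to $\|E_x\|_h^2$. Therefore
$$\|E_x\|_h^2\le1+C\sum_{p,k=1}^N(p+k)^{-2}\le C\log n .$$
This proves the claim.

**Sampling.** Sample the loop at time intervals $1/C_0$, where $C_0\ge2$ is a large absolute integer. List each transfer midpoint twice, once with each type. Consecutive ground states are then at distance at most $1$, which gives (b). Parts (c)–(e) hold by construction. ∎

## 4. Markers

We now let each particle carry a label from a fixed finite alphabet. Local constraints will force every $T$-th particle to be a marker.

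A *label* consists of a letter in $\{\#,\mathsf l,\mathsf r,\mathsf a,\mathsf b\}$, a colour in $\{0,1\}$ and a counter in $\mathbb Z_3$. Labels with letter $\#$ are *markers*. An ordered pair of labels is *allowed* if both of the following hold.

- Its letters are one of $\#\mathsf l,\ \mathsf{ll},\ \#\mathsf x,\ \mathsf{lx},\ \mathsf{xr},\ \mathsf x\#,\ \mathsf{rr},\ \mathsf r\#$, with $\mathsf x\in\{\mathsf a,\mathsf b\}$.
- If the second label is a marker, its counter is $0$ and the two colours differ. Otherwise the colours agree and the counter increases by one.

A word of $N$ labels is *well formed* if all cyclically consecutive pairs are allowed. Such a word contains a marker, because $3\nmid N$. The colours of its markers alternate. Each *block* between consecutive markers reads $\mathsf l\cdots\mathsf l\,\mathsf x\,\mathsf r\cdots\mathsf r$.

Put $\rho=e^{1/(2T-2)}$. On two labels, let $Q$ be the projector onto the pairs that are not allowed, plus $\sum_\xi|\xi\rangle\langle\xi|$ acting on the letters. Here $\xi$ ranges over
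$$|\mathsf{la}\rangle-\rho|\mathsf{ar}\rangle,\qquad|\mathsf b\#\rangle-\rho|\mathsf a\#\rangle,\qquad|\mathsf{br}\rangle-\rho|\mathsf{lb}\rangle,\qquad|\#\mathsf a\rangle-\tfrac\rho e|\#\mathsf b\rangle .$$
Let $\mathcal W$ be the Hilbert space spanned by words of length $N$. Each $Q_{i,i+1}\ge0$ on $\mathcal W$ preserves marker positions, colours, counters and well-formedness.

Consider a block of length $\ell$ in a well-formed word. Its $2\ell$ states form a cycle: $\mathsf a$ travels right, turns into $\mathsf b$, travels left, and turns back. Number the states $0,\dots,2\ell-1$, starting with $\mathsf a$ at the left end. The terms $Q_{i,i+1}$ meeting this block sum to an operator of norm at most $C$. Its quadratic form is
$$\sum_{k=0}^{2\ell-2}|f(k+1)-\rho f(k)|^2+\big|f(0)-\tfrac\rho ef(2\ell-1)\big|^2\ \ge\sum_{k\in\mathbb Z_{2\ell}}\big|g(k+1)-\rho e^{-1/(2\ell)}g(k)\big|^2,\tag{4}$$
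where $f(k)=e^{k/(2\ell)}g(k)$ for $0\le k<2\ell$. There are two cases.

- If $\ell\ne T-1$, then $|\rho e^{-1/(2\ell)}-1|\ge cT^{-2}$. So the form is at least $cT^{-4}\|f\|^2$, however long the block is.
- If $\ell=T-1$, the kernel is spanned by the unit vector $\chi$ with $\chi(k)\propto\rho^k$. On $\chi^\perp$ the form is at least $cT^{-2}\|f\|^2$, by the Poincaré inequality on the cycle.

Let $\omega_0\in\mathcal W$ be the unit vector that starts with a marker of colour $0$ and has all blocks of length $T-1$ in state $\chi$. Let $\omega_r$ be its cyclic shift by $r$ places to the right. The vectors $\omega_0,\dots,\omega_{2T-1}$ are orthonormal. Call their span $\mathcal L$.

A *tape* is a ring of $n$ sites, each empty or holding a labelled particle. We keep definition (2), with particles carrying their labels when they hop. Reading the labels in the order given by the type identifies the $N$-particle space with (positions) $\otimes\,\mathcal W$. The operator $\hat h$ acts only on the positions, and the same holds for other particle numbers. Thus
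$$\hat h_s\ge\frac cn\big(I-\Pi[\Omega_s\otimes\mathcal W]\big).\tag{5}$$

Let $\hat Q$ be the sum over ring edges of $Q$, applied when both sites are occupied. On the $N$-particle space,
$$\hat Q=\sum_{i\in\mathbb Z_N}A_i\otimes Q_{i,i+1},$$
where $A_i$ indicates that particles $i$ and $i+1$ are adjacent. In particular $\hat Q$ annihilates $\Omega_s\otimes\mathcal L$.

Let $D$ project onto the configurations in which site $1$ holds a marker of colour $0$. Put $B=\nu_1-D$ and $\Xi=\Omega_0\otimes\omega_0$. Then $B\ge0$ and $B\Xi=0$.

**Lemma 7.** With $\gamma=c/(nT^4)$ for a suitable $c$,
$$\hat h_0+\hat Q\ge\gamma\big(I-\Pi[\Omega_0\otimes\mathcal L]\big),\qquad\hat h_0+\hat Q+B\ge\gamma\big(I-\Pi[\Xi]\big).$$

*Proof.* By (5) we may assume that there are $N$ particles. Decompose $\mathcal W$ into orthogonal sectors as follows. One sector is spanned by the words that are not well formed. Split the rest by the positions and colours of the markers. Then split each block of length $T-1$ into $\mathbb C\chi\oplus\chi^\perp$. All the operators in the lemma preserve these sectors.

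Fix a sector $\mathcal S$ other than the lines $\mathbb C\omega_r$, and let $P=\Pi[\Omega_0\otimes\mathcal S]$. On this sector there is an operator $Y$ with
$$0\le Y\le\hat Q,\qquad\|Y\|\le C,\qquad PYP\ge cT^{-4}P .$$
For the ill-formed sector, choose a forbidden pair $i(w)$ in each word $w$, and take $Y=\sum_wA_{i(w)}\otimes|w\rangle\langle w|$. In any other sector, some block has the wrong length or lies in $\chi^\perp$. Take $Y=\sum A_i\otimes Q_{i,i+1}$, summed over the pairs meeting that block. In both cases the bounds follow from Lemma 5(c) and (4).

For every $\psi$ in the sector, the triangle inequality for $\|Y^{1/2}\cdot\|$ gives
$$cT^{-4}\|P\psi\|^2\le2\langle\psi,Y\psi\rangle+C\|(I-P)\psi\|^2 .$$
Combined with (5), this yields $\hat h_0+\hat Q\ge c/(nT^4)$ on the sector.

On each sector $\mathbb C\omega_r$, the first inequality of the lemma follows from (5). So does the second when $r=0$. When $r\ne0$ we have $B=\nu_1$ on the sector, and the argument above applies with $Y=B$, by Lemma 5(a). ∎

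## 5. The Hamiltonian

**Layout.** Take a line with locations $1,\dots,N$. Put the data cells at $2,\dots,2m+1$. Add ten tapes, with ring site $x$ at location $\min(x,n+1-x)$. A subscript $j$ on $\hat Q,B,D$ refers to tape $j$.

Write $U_j=\prod_{x=2}^{2m+1}u_{j,x}$, where $u_{j,x}$ is the gate whose leftmost cell is at $x$, or the identity if there is none. For fixed $j$ these gates commute.

**Markers apply gates.** For each $x$, choose $\operatorname{col}(x)\in\{0,1\}$ such that
$$\operatorname{dist}\big(x/2-\operatorname{col}(x)T,\ 2T\mathbb Z\big)\ge T/2 .\tag{6}$$
Let $\hat h_s^{(j)}$ be $\hat h_s$ on tape $j$, with one modification. When a marker of colour $\operatorname{col}(x)$ hops from $x$ to $x+1$, the gate $u_{j,x}$ is applied to the data. The reverse hop applies its inverse.

A change of basis removes these gates. Let $R_x$ count the markers of colour $\operatorname{col}(x)$ on tape $j$. We count on sites $1,\dots,x$ if $s$ has type I, and on sites $2,\dots,x$ if $s$ has type II. Define the unitary
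$$W_{j,s}=\prod_xu_{j,x}^{\,\bar R_x-R_x},\qquad\bar R_x=\Big\lceil\frac{x/2-\operatorname{col}(x)T}{2T}\Big\rceil .$$
It depends on $s$ only through the type. Under $\hat h_s$, the count $R_x$ changes only by hops across the edge $(x,x+1)$. Hence
$$\hat h_s^{(j)}=W_{j,s}\,\hat h_s\,W_{j,s}^\dagger .\tag{7}$$
Moreover $W_{j,s}$ commutes with $\hat Q_j$, $B_j$ and $D_j$.

In the state $\Xi$ we have $R_x=\lceil(N_x-\operatorname{col}(x)T)/(2T)\rceil$. By (6), this equals $\bar R_x$ whenever $|N_x-x/2|<T/2$. Lemma 5(b) therefore gives
$$\big\|(W_{j,0}-I)\,\Pi[\Xi]_j\big\|\le\eta:=2n^{-10}.\tag{8}$$
So a tape at rest acts almost trivially on the data.

**The controller.** The controller moves on a graph with a home vertex $*$ and vertices $(j,s)$, where $1\le j\le10$ and $s\in\mathbb Z_L$. The edges join $(j,s)$ to $(j,s+1)$, and $*$ to $(j,0)$.

At the vertex $(j,s)$, tape $j$ is *active* and the other tapes are *parked*. At $*$, all tapes are parked. Put
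$$H_{v,j}=\begin{cases}\hat h_s^{(j)}+\hat Q_j&\text{if }v=(j,s),\\ \hat h_0^{(j)}+\hat Q_j+B_j&\text{if tape $j$ is parked at }v.\end{cases}$$
Define
$$H_0=\sum_v|v\rangle\langle v|\otimes\sum_jH_{v,j},$$
$$\begin{aligned}H_1={}&\sum_{j,s}\Big(|j,s\rangle\langle j,s|+|j,s{+}1\rangle\langle j,s{+}1|-o_s^{-1}\big(|j,s{+}1\rangle\langle j,s|+|j,s\rangle\langle j,s{+}1|\big)\Big)\\&+2\sum_j\big(|*\rangle-|j,0\rangle\big)\big(\langle*|-\langle j,0|\big)\otimes D_j,\end{aligned}$$
and
$$H=H_0+\varepsilon H_1,\qquad\varepsilon=\gamma T^{-5}.$$
The graph has bounded degree and $o_s\ge1/2$, so $\|H_1\|\le C$. In Section 7 we encode the controller locally.

## 6. The gap

**Proposition 8.** There are a number $\delta\asymp n^{-1}T^{-13}$ and a unit vector $\Psi$ such that
$$H\ge\delta\big(I-\Pi[\Psi]\big)-C\delta/T,\qquad\langle\Psi,H\Psi\rangle\le C\delta/T .$$
For each basis configuration $z$ of the controller and tapes, the component $\Psi(z)\in\mathcal D$ is a scalar times a product of gates applied to $\Phi$.

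*Proof.* **Step 1: the low-energy space of $H_0$.** Consider tuples $f=(f_*,(f_{j,s}))$ with
$$f_*\in\mathcal D,\qquad f_{j,s}\in\mathcal W\otimes\mathcal D,\qquad f_{j,0}\in\mathcal L\otimes\mathcal D .$$
Define the isometry
$$\mathcal Jf=|*\rangle\otimes\Xi^{\otimes10}\otimes f_*+\sum_{j,s}|j,s\rangle\otimes\Xi^{\otimes9}\otimes W_{j,s}(\Omega_s\otimes f_{j,s}),$$
where the factors $\Xi$ sit on the parked tapes. Let $P=\mathcal J\mathcal J^\dagger$.

Fix a vertex $v$. By Lemma 7, (7) and (8), each parked tape satisfies
$$H_{v,j}\ge\gamma(I-\Pi[\Xi]_j)-2\gamma\eta .$$
By (5), Lemma 7 and (7), the active tape satisfies $H_{v,j}\ge\gamma(I-P_v)$. Here $P_v$ projects onto the vectors $W_{j,s}(\Omega_s\otimes f_{j,s})$ allowed above.

These ten projectors act on disjoint tensor factors, because only $P_v$ involves the data. Their product is the block of $P$ at $v$. Hence
$$H_0\ge\gamma(I-P)-C\eta .\tag{9}$$

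**Step 2: the form of $H_1$ on this space.** For a marker $w$ of colour $i$, put $U_j(w)=\prod_{x:\operatorname{col}(x)=i}u_{j,x}$. For any other label put $U_j(w)=I$. Define a unitary on $\mathcal W\otimes\mathcal D$ by
$$G_j\big(|w_1\cdots w_N\rangle\otimes\phi\big)=|w_Nw_1\cdots w_{N-1}\rangle\otimes U_j(w_N)\phi .$$
During $2T$ shifts of $\omega_0$, exactly one marker of each colour passes from the end to the front. So
$$G_j^{2T}(\omega_0\otimes\phi)=\omega_0\otimes U_j\phi .\tag{10}$$

We compute the contribution of each edge to $\langle\mathcal Jf,H_1\mathcal Jf\rangle$.

*Edges between steps of the same type.* Here $W_{j,s}=W_{j,s+1}$, and the overlap $o_s$ cancels the coefficient $o_s^{-1}$. The contribution is $\|f_{j,s+1}-f_{j,s}\|^2$.

*The change I→II.* Site $1$ is empty, so the two types give the same word and the same counts $R_x$. The contribution is again $\|f_{j,s+1}-f_{j,s}\|^2$.

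*The change II→I.* Site $1$ is occupied. Its label moves from the end of the word to the front, and is now included in the counts $R_x$. Therefore
$$W_{j,s}(\Omega_s\otimes f_{j,s})=W_{j,s+1}(\Omega_{s+1}\otimes G_jf_{j,s}).$$
The contribution is $\|f_{j,s+1}-G_jf_{j,s}\|^2$.

*The home edges.* The contribution is $2\|D_j(\Xi\otimes f_*-W_{j,0}(\Omega_0\otimes f_{j,0}))\|^2$. By (8), we may replace $\Xi\otimes f_*$ by $W_{j,0}(\Xi\otimes f_*)$ at a cost $C\eta\|f\|^2$. Then $W_{j,0}$ drops out, since it commutes with $D_j$. For labels in $\mathcal L$ we have $D_j=\nu_1\otimes\Pi[\omega_0]$. Lemma 5(a) leaves $\|\omega_0\otimes f_*-\Pi[\omega_0]f_{j,0}\|^2$.

Let $G_{j,s}=G_j$ at the change II→I, and $G_{j,s}=I$ otherwise. We have shown that
$$\big|\langle\mathcal Jf,H_1\mathcal Jf\rangle-\mathcal E(f)\big|\le C\eta\|f\|^2,\tag{11}$$
where
$$\mathcal E(f)=\sum_{j,s}\|f_{j,s+1}-G_{j,s}f_{j,s}\|^2+\sum_j\big\|\omega_0\otimes f_*-\Pi[\omega_0]f_{j,0}\big\|^2 .$$

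**Step 3: the gap of $\mathcal E$.** Define $f^\Phi$ by
$$f^\Phi_*=\Phi,\qquad f^\Phi_{j,s}=\sum_{r=0}^{2T-1}G_j^r(\omega_0\otimes\Phi).$$
By (10), $\mathcal E(f^\Phi)=0$. We claim that
$$\operatorname{dist}(f,\mathbb Cf^\Phi)^2\le C_1T^4\,\mathcal E(f)\tag{12}$$
for an absolute constant $C_1$.

Write $\mathcal E=\mathcal E(f)$ and fix $j$. Cauchy–Schwarz around the cycle gives
$$\|f_{j,s}-f_{j,0}\|\le\sqrt{L\mathcal E},\qquad\|G_jf_{j,0}-f_{j,0}\|\le\sqrt{L\mathcal E}.$$
Since $f_{j,0}\in\mathcal L\otimes\mathcal D$, it has an orthogonal expansion $f_{j,0}=\sum_{r=0}^{2T-1}G_j^r(\omega_0\otimes\phi_r)$. By (10),
$$\sum_{r=1}^{2T-1}\|\phi_r-\phi_{r-1}\|^2+\|U_j\phi_{2T-1}-\phi_0\|^2=\|G_jf_{j,0}-f_{j,0}\|^2\le L\mathcal E .$$
The home edge gives $\|\phi_0-f_*\|\le\sqrt{\mathcal E}$. Since $L\le CT$, it follows that
$$\|\phi_r-f_*\|\le CT\sqrt{\mathcal E},\qquad\|U_jf_*-f_*\|\le CT\sqrt{\mathcal E}.$$

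This holds for every $j$. So by (1) there is a scalar $\alpha$ with $\|f_*-\alpha\Phi\|\le CT\sqrt{\mathcal E}$. Therefore $\|f_{j,s}-\alpha f^\Phi_{j,s}\|^2\le CT^3\mathcal E$. Summing over the $O(T)$ vertices proves (12).

**Step 4: conclusion.** Put $\Psi=\mathcal Jf^\Phi/\|f^\Phi\|$ and $\delta=\varepsilon/(C_1T^4)$. Let $\psi$ be a unit vector, and write $P\psi=\mathcal Jf$ and $p=\|(I-P)\psi\|$. By (9), (11), (12) and $\|H_1\|\le C$,
$$\begin{aligned}\langle\psi,H\psi\rangle&\ge\gamma p^2-C\varepsilon p+\varepsilon\mathcal E(f)-C\eta\\&\ge\tfrac\gamma2p^2+\delta\big(1-p^2-|\langle\Psi,\psi\rangle|^2\big)-C\varepsilon^2/\gamma-C\eta .\end{aligned}$$
We have $\delta\le\gamma/2$, and both $\varepsilon^2/\gamma$ and $n\eta$ are at most $C\delta/T$. This proves the operator inequality.

Next we bound the energy of $\Psi$. Its labels lie in $\mathcal L$, so the active terms of $H_0$ annihilate it. Each parked term has norm at most $Cn$ and annihilates $W_{j,0}(\Xi\otimes\cdot)$. By (8) and (11), $\langle\Psi,H\Psi\rangle\le Cn\eta\le C\delta/T$.

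Finally, the vectors $\omega_r$ have disjoint supports. So at most one $r$ contributes to any configuration $z$, and $\Psi(z)$ has the stated form. ∎

By the min–max principle, $H$ has a unique ground state $\Psi_{\rm gs}$, with energy $E_{\min}$, and
$$\Delta(H)\ge\delta/2,\qquad|E_{\min}|\le C\delta/T,\qquad|\langle\Psi,\Psi_{\rm gs}\rangle|^2\ge1-C/T .\tag{13}$$

## 7. Proofs of Theorem 1 and Corollary 2

**Schmidt coefficients.** Cut the line between the two halves of the data, with the controller on the left. We use a diamagnetic comparison.

Let $H'$ be the same Hamiltonian with $\mathcal D$ replaced by $\mathbb C$ and all gates replaced by $1$. Inequality (1) holds trivially in that case. So the proof of Proposition 8 applies, and $H'\ge-C\delta/T$.

View $H$ as a matrix indexed by configurations $z$, with entries acting on $\mathcal D$. Its diagonal entries are $H'_{zz}I$. For $z\ne z'$ we have $H'_{zz'}\le0$, and $H_{zz'}$ equals $H'_{zz'}$ times the identity, a gate or the inverse of a gate.

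For a vector $\psi$, let $[\psi](z)$ be the largest singular value of $\psi(z)\in\mathcal D$ across the cut. This is a norm of $\psi(z)$. Gates preserve it, since each gate acts within one half.

For $t\ge0$ and large $k$, the matrix $I-tH'/k$ has nonnegative entries, and
$$[(I-tH/k)\psi]\le(I-tH'/k)[\psi]\quad\text{entrywise.}$$
Iterating $k$ times and letting $k\to\infty$ gives $[e^{-tH}\psi]\le e^{-tH'}[\psi]$.

By Proposition 8, $[\Psi](z)=2^{-m}\|\Psi(z)\|$. Let $\zeta$ be a unit product vector across the cut. Each $\zeta(z)$ is again a product vector. Hence
$$|\langle\zeta,e^{-t(H-E_{\min})}\Psi\rangle|\le e^{tE_{\min}}\sum_z\|\zeta(z)\|\,\big(e^{-tH'}[\Psi]\big)(z)\le2^{-m}e^{Ct\delta/T}.$$
By (13), the vector $e^{-t(H-E_{\min})}\Psi$ is within $e^{-t\delta/2}$ of $\langle\Psi_{\rm gs},\Psi\rangle\Psi_{\rm gs}$. Taking $t=2m/\delta$, we obtain for large $m$
$$|\langle\zeta,\Psi_{\rm gs}\rangle|\le2\big(2^{-m}e^{Cm/T}+e^{-m}\big)\le2^{-m/2}.\tag{14}$$
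So all Schmidt coefficients of $\Psi_{\rm gs}$ are at most $2^{-m/2}$.

**A local controller.** Give the vertex $(j,s)$ the position $y(s)$ and the *mode* $(j,\text{stage of }s)$. Give $*$ position $0$ and a mode of its own.

Use registers $0,\dots,T$, with register $y$ at location $2y+1$ on the line. Encode a vertex $v$ of position $y$ by writing its mode in the registers before $y$, its name in register $y$, and a blank in the later registers. By Lemma 6(d), each register needs only boundedly many states.

The code words are exactly the strings that satisfy three local conditions:

- the first register is not blank;
- the last register does not hold a mode;
- each adjacent pair is two equal modes, a mode followed by a vertex of that mode, a vertex followed by a blank, or two blanks.

On code words, the mode can be read from register $0$, and $|v\rangle\langle v|$ can be read from one register. For an edge $vv'$, the operator $|v'\rangle\langle v|$ is realized on at most two adjacent registers, because the mode changes only at position $0$. All these operators preserve the span of the code words.

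By Lemma 6(e), $H$ is the sum of the local operator $\sum_j(\hat h_0^{(j)}+\hat Q_j)\ge0$ and $O(T)$ terms involving the controller. Each of these terms has bounded norm and bounded range. Each location meets boundedly many of them.

Add a penalty $C_2T$ for each violated condition, with $C_2$ a large constant. The complement of the code space is invariant and now has energy at least $1$. So (13) and (14) remain valid.

**Normalization.** Group boundedly many locations into each site, respecting the cut, so that all terms become nearest-neighbour. Drop the additive constant and divide by $CT$, so that all terms have norm at most $1$. The gap is now at least $c/(nT^{14})$.

Given $d$, take $m=\lfloor d/4\rfloor-1$, so that $N\le d$. Add decoupled ancillas pinned by on-site fields, to reach exactly $d$ sites of a common dimension $q$. This proves Theorem 1. ∎

*Proof of Corollary 2.* The ground state has entropy at least $2cd$. Its overlap with a unit vector of TT rank $r$ is at most $\sqrt r\,e^{-cd}$. Choosing $d\asymp1/(\Delta\log^{14}(1/\Delta))$ gives items 1 and 2. The upper bound in item 1 is from [4, 9].

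For item 3, take $\beta=Cd^2\log^{14}d$ with $C$ large. The Gibbs state then has weight at most $q^{-d}$ outside the ground state. By Fannes' inequality, its mutual information is $2S-o(1)\ge c\sqrt\beta/\log^7\beta$. ∎

## 8. Proof of Theorem 3

This section uses its own notation. Put $s=\lceil\log_2r\rceil$ and $n=16s$. We may assume $\kappa\le n^2$, because the example for $\kappa=n^2$ already gives error at least $e^{-Cn}$.

**The system.** Take a ring of $n$ sites. Each site has a fixed qubit and a slot. The slot is either empty or holds a particle, which carries a qubit and a flag bit.

Fold the ring into a line of $n/2$ sites, each of dimension $100$. The middle cut of the line splits the ring into two arcs of length $n/2$.

Let $\Sigma_x$ exchange slots $x$ and $x+1$ if exactly one of them is empty, and act as the identity otherwise. Put
$$K=\frac1{2n}\sum_x(I+\Sigma_x),\qquad A=I-\theta K,\qquad\theta=1-\frac1\kappa .$$
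Since $0\le K\le I$, the spectrum of $A$ lies in $[1/\kappa,1]$.

A *configuration* is a placement of $15s$ particles, exactly one of them flagged. Number the particles cyclically, starting from the flag. There are at most $n2^n$ configurations. The operator $K$ induces a Markov chain on them, in which each possible jump has probability $1/(2n)$.

For configurations $z,z'$, let $b_{z,z'}$ be the unit vector with configuration $z'$ in which particle $i$ is maximally entangled with the fixed qubit at its position in $z$. The remaining fixed qubits are in state $|0\rangle$. Then $b=b_{z,z}$ has rank one, and
$$A^{-1}b=\sum_{z'}G(z,z')\,b_{z,z'},\qquad G=\sum_{t\ge0}\theta^tK^t .$$

Call $z'$ *far* from $z$ if at least $11s$ particles lie in different arcs in $z$ and $z'$. In that case $b_{z,z'}$ has at least $2^{11s}\ge2r$ nonzero Schmidt coefficients, all equal. Projecting onto a configuration does not increase the rank. So every $u$ of TT rank at most $r$ satisfies
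$$\|u-A^{-1}b\|\ge G(z,z')/\sqrt2\qquad\text{whenever $z'$ is far from $z$.}\tag{15}$$

**Reaching a far configuration.** Let $Y_t$ be the total signed displacement of all particles after $t$ steps. The displacements of any two particles differ by at most the number of holes, which is $s$.

When $Y_t=15s\cdot n/2$, every particle has therefore moved by $n/2$, up to an error of at most $s$. All but $4s$ particles have then changed arcs. Since $Y$ changes by at most one per step, the event $\mathcal F=\{Y_t\ge n^2/2\}$ implies a visit to a far configuration by time $t$.

Put $\beta=\kappa^{-1/2}$ and $t=\lceil20n^2/\beta\rceil$, so that $\beta^2t\ge1$. Start from a uniform configuration. Let $\mathbb P$ be the law of the chain. Let $\tilde{\mathbb P}$ be the tilted law, in which right and left jumps have probabilities $(1\pm\beta)/(2n)$.

Every configuration has equally many possible right and left jumps. So the uniform law is stationary for the tilted chain. Under it, the expected number of possible right jumps is $15s^2/(n-1)\ge n/20$. Splitting $Y_t$ into drift and martingale parts gives
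$$\tilde{\mathbb E}Y_t\ge\beta t/20\ge n^2,\qquad\tilde{\mathbb E}Y_t^2\le2\beta^2t^2+2t\le4\beta^2t^2 .$$
The second-moment inequality now gives $\tilde{\mathbb P}(\mathcal F)\ge c$.

Over $t$ steps, the relative entropy of $\tilde{\mathbb P}$ with respect to $\mathbb P$ is at most $\beta^2t$. By data processing,
$$\tilde{\mathbb P}(\mathcal F)\log\frac1{\mathbb P(\mathcal F)}\le\beta^2t+\log2 .$$
So $\mathbb P(\mathcal F)\ge e^{-C\beta^2t}$. Also $\theta^t\ge e^{-2\beta^2t}$. Hence there are $z$ and a far $z'$ with
$$G(z,z')\ge\frac{e^{-C\beta^2t}}{n2^n}\ge\exp\Big(-Cn-\frac{Cn^2}{\sqrt\kappa}\Big).$$
Finally, $\|A^{-1}b\|\le\kappa\le n^2$ and $n\le C\log r$. Together with (15), this proves Theorem 3. ∎

## References

1. D. Aharonov, A. W. Harrow, Z. Landau, D. Nagaj, M. Szegedy, U. Vazirani, *Local tests of global entanglement and a counterexample to the generalized area law*, FOCS 2014; arXiv:1410.0951.
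2. P. W. Anderson, *Infrared catastrophe in Fermi gases with local scattering potentials*, Phys. Rev. Lett. 18 (1967).
3. A. Anshu, S. Balasubramanian, J. Haferkamp, A. W. Harrow, X. Tan, *Depth-1 expanders on the unitary group and applications*, arXiv:2609.01605.
4. I. Arad, A. Kitaev, Z. Landau, U. Vazirani, *An area law and sub-exponential algorithm for 1D systems*, arXiv:1301.1162.
5. P. Gelß, S. Matera, R. Schneider, A. Uschmajew, *On low-rank tensor train approximability for linear nearest neighbor systems*, arXiv:2607.06453.
6. D. Gottesman, M. B. Hastings, *Entanglement vs. gap for one-dimensional spin systems*, New J. Phys. 12 (2010) 025002.
7. M. B. Hastings, *An area law for one dimensional quantum systems*, J. Stat. Mech. (2007); arXiv:0705.2024.
8. J. B. Hough, M. Krishnapur, Y. Peres, B. Virág, *Determinantal processes and independence*, Probab. Surveys 3 (2006).
9. Y. Huang, *Area law in one dimension: degenerate ground states and Rényi entanglement entropy*, arXiv:1403.0327.
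10. M. Ippoliti, D. M. Long, *Infinite temperature at zero energy*, preprint (2025).
11. S. Irani, *Ground state entanglement in one-dimensional translationally invariant quantum systems*, J. Math. Phys. 51 (2010) 022101.
12. T. Kuwahara, Á. M. Alhambra, A. Anshu, *Improved thermal area law and quasi-linear time algorithm for quantum Gibbs states*, Phys. Rev. X 11 (2021); arXiv:2007.11174.
13. Y. Shalom, *Bounded generation and Kazhdan's property (T)*, Publ. Math. IHÉS 90 (1999).
14. D. J. Thouless, *Quantization of particle transport*, Phys. Rev. B 27 (1983).
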